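\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}
\newcommand{\bP}{\mathbb P}\newcommand{\bE}{\mathbb E}\newcommand{\bH}{\mathbb H}
\newcommand{\bR}{\mathbb R}\newcommand{\bC}{\mathbb C}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cS}{\mathcal S}
\newcommand{\ep}{\varepsilon}\newcommand{\ind}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}\newcommand{\Real}{\operatorname{Re}}
\newcommand{\SLE}{\mathrm{SLE}}\newcommand{\Cardy}{\operatorname{Cardy}}

\title{Critical planar percolation: invisibility of a defect line}
\author{Claude}
\date{Autonomous unpublished manuscript}

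\begin{document}
\maketitle

\begin{abstract}
Take critical site percolation on the triangular lattice and give one row an arbitrary parameter $p\in(0,1)$. We prove that the scaling limit does not change; in particular, Cardy's formula still holds. At mesh $1/n$, the parameter may even tend to $0$ or $1$, down to a sharp threshold $\min(p,1-p)=n^{-1/3+o(1)}$. This follows from a constructive form of the Schramm--Smirnov gluing theorem for a row: with high probability, a crossing can be chosen to meet the row in a bounded number of sites. The main input is an exact identity between percolation through a line with prescribed openings and the parity of the number of times $\SLE_{8/3}$ crosses these openings.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

How much of a critical system survives when its couplings are changed along a line? The answer depends on the model. In the planar Ising model a defect line is always felt, and the critical exponents on it vary continuously with its strength \cite{Bar79,MP80}. For percolation, the four-arm exponent $5/4$ exceeds $1$ \cite{SW01}, so a typical line carries no pivotal site, and a weak defect should disappear at large scales. This says nothing about strong defects. A nearly closed line is very different from a typical one, and power counting does not exclude a transition, at some intermediate strength, to another scale-invariant behaviour.

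Rigorous work on defect lines has concerned other aspects. Zhang \cite{Zha94} showed that critical bond percolation on $\mathbb Z^2$ has no infinite cluster, whatever the parameter $p<1$ on an axis, and Newman and Wu \cite{NW97} obtained the analogue in high dimensions. Friedli, Ioffe and Velenik \cite{FIV13} studied a defect in a subcritical bulk. None of these results identifies the scaling limit.

The problem is tied to that of \emph{gluing}. Schramm and Smirnov \cite{SS11} proved that the scaling limits on the two sides of a smooth curve determine the scaling limit in the plane. Their theorem does not say how. The simplest conceivable rule is that a crossing exists exactly when there is a finite chain of clusters, each on one side of the curve and each touching the next. The difficulty is that natural crossings, such as the lowest one, meet a line in a set of positive dimension. The question of whether finite chains suffice is not ours: we recall it being discussed in connection with \cite{SS11} and with unpublished work of Pete and Werner. We know of no written answer.

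This paper answers both questions for a row of the triangular lattice.

\subsection{Definition of the model}

Consider the triangular lattice $\frac1n(\mathbb Z+e^{i\pi/3}\mathbb Z)$, and let $L$ be its row of sites on the real axis. In the configuration $\omega$, sites are independently open or closed with probability $1/2$. Independently, each site of $L$ is \emph{marked} with probability $s_n\in(0,1]$.

A \emph{quad} $Q$ is a polygonal Jordan domain with two disjoint boundary arcs, its \emph{ends}. The dual quad $Q^*$ has the two other arcs as ends. We discretise quads as unions of hexagons, so that there is either an open path between the ends of $Q$ or a closed path between the ends of $Q^*$, but not both. The first event is written $\cC(Q)$, and such a path is a \emph{crossing}. By Smirnov's theorem \cite{Smi01}, $\bP[\omega\in\cC(Q)]$ converges to the value $\Cardy(Q)$ predicted in \cite{Car92}.

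Let $\pi^+(k)$ be the probability that a site adjacent to $L$ is joined to distance $k/n$ by an open path in its half-plane. Then $\pi^+(k)=k^{-1/3+o(1)}$ \cite{SW01}. The relevant scale is
\[
\sigma_n:=\frac1{n\,\pi^+(n)^2}=n^{-1/3+o(1)} .
\]

\subsection{Finite gluing and invisibility of the defect}

Let $\cF_K(Q)$ be the event that $\omega$ has a crossing of $Q$ containing at most $K$ sites of $L$, all of them marked.

\begin{theorem}[Finite gluing]\label{thm:main}
Assume that $s_n/\sigma_n\to\infty$. For every quad $Q$ and $\ep>0$, there exists $K$ such that for all $n$ large enough,
\[
\bP[\omega\in\cC(Q)\text{ but }\cF_K(Q)\text{ fails}]\le\ep .
\]
\end{theorem}

The statement is already of interest for $s_n=1$, where it gives the finite-chain rule. The marks lead to the result on defects.

\begin{corollary}[Invisibility of a defect line]\label{cor:defect}
Assume that $s_n/\sigma_n\to\infty$. Let $\omega'$ be any random configuration that agrees with $\omega$ outside $L$ and at the marked sites. Then, for every quad $Q$, the probability that exactly one of $\omega,\omega'$ belongs to $\cC(Q)$ tends to $0$.

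In particular, give the sites of $L$ a parameter $p_n$ with $\min(p_n,1-p_n)/\sigma_n\to\infty$, for instance any fixed $p\in(0,1)$. Then the joint limit law of the crossing events is that of critical percolation, and Cardy's formula holds.
\end{corollary}

The scale $\sigma_n$ cannot be improved.

\begin{proposition}[Sharpness]\label{prop:sharp}
If the sites of $L$ have parameter $p_n$ with $p_n/\sigma_n\to0$, the probability that $[-1,1]^2$ is crossed from top to bottom tends to $0$.
\end{proposition}

\subsection{An exact formula for a line with openings}

Fix $\mathbf x=(x_1<\dots<x_{2m})$ and a large $R$. Declare the sites of $L$ open in the intervals $[x_{2k-1},x_{2k}]$ and closed elsewhere in $(-R,R)$. Slit the plane along $\bR\setminus(-R,R)$, and call $I^+$ and $I^-$ the upper and lower sides of the slit. Let $w_R(\mathbf x)$ be the limit, as $n\to\infty$, of the probability that an open path joins $I^+$ to $I^-$.

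Separately, let $\gamma$ be a chordal $\SLE_{8/3}$ from $0$ to $\infty$ in $\bH$. Set $\tau(z)=1$ if $z$ is to the right of $\gamma$ and $\tau(z)=-1$ if it is to the left.

\begin{theorem}[Percolation and $\SLE_{8/3}$ parities]\label{thm:identity}
There exist $c_1,c_2>0$ such that for every $m$ and $\mathbf x$, the following limits exist and are equal:
\[
\lim_{R\to\infty}c_1R^{2/3}w_R(\mathbf x)
=\lim_{r\to0}c_2\,r^{-2/3}\,\bP\Big[\prod_{j=1}^{2m}\tau(i+rx_j)=-1\Big].
\]
\end{theorem}

Here is why this matters. Cut a segment into small windows and open each one with probability $\delta$. The average of the product on the right is $(1-2\delta)^N$, where $N$ is the number of windows whose endpoints are separated by the curve. If $N$ is not zero, it is very large. The result is therefore almost independent of $\delta$: a nearly closed line transmits as well as a nearly open one.

Theorem~\ref{thm:identity} is in the spirit of the physics literature. Gamsa and Cardy \cite{GC06} predicted that parities of self-avoiding loops satisfy the null-vector equations of $\SLE_6$, and computed the four-point function. Simmons and Cardy \cite{SC09} and Alekseev \cite{Ale21} applied these equations to $\SLE_{8/3}$, and Beliaev and Johansson Viklund \cite{BV13} proved the resulting two-point formula. We need the equations for any number of points, and we prove them below. The use of conformal restriction to obtain a Ward identity comes from Doyon, Riva and Cardy \cite{DRC06}. Identifying solutions through their behaviour at collisions is a standard method; see \cite{FK15}.

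\subsection{Open questions}

\begin{question}
Extend Theorem~\ref{thm:main} from a lattice row to an arbitrary smooth curve.
\end{question}

\begin{question}
Is a defect line of arbitrary strength invisible for the critical random-cluster model with $1<q<2$?
\end{question}

Conformal invariance of bond percolation on $\mathbb Z^2$ was recently announced in \cite{OAI26}. We expect our proof to carry over to that setting, but we have not checked the details.

\subsection*{Organisation of the paper}
Section~\ref{sec:prelim} collects the known results that we use and two lemmas on $\SLE_{8/3}$. Section~\ref{sec:bpz} derives the null-vector equations, and Section~\ref{sec:identity} proves Theorem~\ref{thm:identity}. Section~\ref{sec:thick} shows that $N$ is either zero or large. The percolation results are proved in Section~\ref{sec:perco}.

\subsection*{Constants}
The letters $c$ and $C$ denote positive constants that may change from line to line. They may depend on fixed quads, discs and test functions, but never on $n$, on the window size $\ell$, or on the domain in which an SLE is run.

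\section{Preliminaries}\label{sec:prelim}

\subsection{Percolation}

We use the Harris and BK inequalities and the RSW estimates freely, as well as two further facts.

\smallskip\noindent\textbf{(P1)} \emph{Half-plane arms} \cite{SW01,Nol08}. The probability of an open half-plane path from distance $k/n$ to distance $k'/n$ of a point of $L$ is comparable to $\pi^+(k')/\pi^+(k)$, which is at least $c(k/k')^{2/5}$. In particular,
\begin{equation}\label{eq:sumpi}
\sum_{k\le k'}\pi^+(k)^2\le Ck'\pi^+(k')^2 .
\end{equation}
By Cardy's formula, the limiting probability of such a path from distance $r$ to distance $R$ is comparable to $(r/R)^{1/3}$.

\smallskip\noindent\textbf{(P2)} \emph{Polygons} \cite{Smi01,CN07,Dub06}, \cite[Appendix B]{LPW}. Colour the boundary arcs between $2N$ marked points alternately open and closed. Open connections induce a partition of the open arcs. The probability of each partition has a conformally invariant scaling limit. In $\bH$, this limit is a smooth function of the marked points $z_1<\dots<z_{2N}$, annihilated by the operators
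\begin{equation}\label{eq:D}
\cD_i:=3\partial_i^2+\sum_{j\ne i}\frac2{z_j-z_i}\,\partial_j .
\end{equation}

\subsection{Known properties of $\SLE_{8/3}$}

From now on SLE means chordal $\SLE_{8/3}$. For a simply connected domain $D$ with two marked boundary points, let $\bP_D$ be its law and let $\phi:D\to\bH$ be a conformal map sending the marked points to $0$ and $\infty$. Write
\[
S_D(z)=\sin\arg\phi(z),\qquad r_D(z)=\dist(z,\partial D),\qquad d(z)=\dist(z,\gamma).
\]

\noindent\textbf{(S1)} SLE is a simple curve. It is Markov and reversible, and conditioned to stay in a simply connected subdomain that agrees with $D$ near the marked points, it is an SLE in that subdomain \cite{RS05,LSW03}. Restriction also holds around a hole \cite{Bef03}, \cite[Section 5]{Wer08}. Let $H,H'\subset\bH$ be closed topological discs, and let $\Psi:\bH\setminus H\to\bH\setminus H'$ be conformal, with $\Psi(\bR)=\bR$, $\Psi(0)=0$ and $\Psi(w)=w+O(1)$ at infinity. Then, for bounded $F$,
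\begin{equation}\label{eq:restriction}
\bE[F(\Psi(\gamma));\gamma\cap H=\emptyset]=\Psi'(0)^{5/8}\,\bE[F(\gamma);\gamma\cap H'=\emptyset].
\end{equation}

\noindent\textbf{(S2)} In $\bH$, we have $\bE[\tau(z)]=\cos\arg z$ \cite{Sch01}. Moreover \cite{SC09,BV13}, with $y=|z-w|^2/|z-\bar w|^2$,
\[
2\,\bP[\tau(z)\ne\tau(w)]=1-\cos(\arg z-\arg w)+S_\bH(z)S_\bH(w)\,y\;{}_2F_1(1,\tfrac43;\tfrac53;1-y).
\]
As $y\to0$, the function $y\,{}_2F_1(1,\frac43;\frac53;1-y)$ is equivalent to a positive multiple of $y^{1/3}$.

\smallskip\noindent\textbf{(S3)} By \cite[Theorem 1.1]{RZ17} and Koebe's theorem, for $r=r_D(z)$ and $\ep\le r/2$,
\[
\bP_D[d(z)\le\ep]\le CS_D(z)^2(\ep/r)^{2/3}.
\]
If $\ep\le|z-w|\le r/4$, then $\bP_D[d(z)\le\ep,\,d(w)\le\ep]\le C(\ep/r)^{2/3}(\ep/|z-w|)^{2/3}$.

\smallskip\noindent\textbf{(S4)} In $\bH$, with the capacity parametrisation and Loewner maps $g_t$, the following hold.
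\begin{itemize}
\item[(a)] An annulus with radii $r<R$ in a fixed compact set is crossed $k$ times with probability at most $C_k(r/R)^{\lfloor k/2\rfloor-1}$ \cite[Theorem 1.2]{Wns12}.
\item[(b)] A fixed bounded set is visited after time $T$ with probability at most $CT^{-c}$ \cite[Theorem 1.1]{FL15}.
\item[(c)] With probability at least $1-Cy^c$, the map $g_1^{-1}$ sends every real interval of length $y$ to a set of diameter at most $y^c$. This is the union bound over \cite[Corollary 3.5]{RS05} carried out in the proof of \cite[Theorem 5.2]{RS05}.
\end{itemize}

\subsection{Resampling the curve in a disc}\label{sec:arcs}

Let $B=B(z_0,3\rho)$ and $B'=B(z_0,2\rho)$, with $\overline B\subset D$. Finitely many excursions of $\gamma$ in $B$ meet $\overline{B'}$; call their number $M$. The \emph{arc} $\gamma_i$ is the part of the $i$-th such excursion between its first and last visits to $\overline{B'}$. Let $\cG_i$ be generated by the parts of $\gamma$ before and after $\gamma_i$. Remove these two parts from $B$, and let $D_i$ be the component containing the interior of $\gamma_i$. It is simply connected.

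\begin{lemma}\label{lem:resample}
Given $\cG_i$, the arc $\gamma_i$ is an SLE in $D_i$. The values of $\tau$ outside $\overline B$ are $\cG_i$-measurable. In $D_i$, the function $\tau$ coincides with the side function of $\gamma_i$.
\end{lemma}

\begin{proof}
Run $\gamma$ until its $i$-th arc begins, and its time reversal until its own $j$-th arc begins. If the two pieces are disjoint, the middle part is an SLE in the remaining domain, by the Markov property and reversibility. The event $M=i+j-1$ says that this middle part stays in $B$. Restriction gives the first claim. The others are topological.
\end{proof}

Let $d_2(z)$ be the minimum of $\rho/2$ and the distance from $z$ to the second closest arc. The next lemma says that distinct arcs rarely come close to each other.

\begin{lemma}\label{lem:fourarm}
For SLE in $\bH$, we have $\bE\int_{B(z_0,\rho)}d_2(z)^{-2}\,dz<\infty$.
\end{lemma}

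\begin{proof}
Let $\Gamma_{ij}$ be the family of curves in $\bH\setminus\gamma$ joining $\gamma_i$ to $\gamma_j$, and let $\Gamma=\bigcup_{i<j}\Gamma_{ij}$. If $z\in B(z_0,\rho)$ and $d_2(z)<\rho/2$, each circle around $z$ with radius in $(d_2,2d_2)$ contains a curve of $\Gamma$. Hence the Hardy--Littlewood maximal function of any metric admissible for $\Gamma$ is at least $c/d_2(z)$ at $z$. The $L^2$ maximal inequality gives
\[
\int_{B(z_0,\rho)}d_2^{-2}\le C+C\operatorname{mod}\Gamma\le C+CM^2\max_{i<j}\operatorname{mod}\Gamma_{ij}.
\]

The variable $M$ has all moments. Indeed, cover $\partial B(z_0,5\rho/2)$ by $J$ discs of radius $C\rho/J$. If $M\ge kJ$, one of them meets $k$ excursions. By (S4a), this has probability at most $C_kJ^{2-\lfloor k/2\rfloor}$.

Finally, the maximum has an exponential tail. Take $y$ small and $T=y^{-c}$, with $c$ as in (S4c). By scaling, (S4b) and (S4c), the following hold outside an event of probability $Cy^{c'}$:
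\begin{itemize}
\item $\gamma$ avoids $\overline B$ after time $T$;
\item the real interval corresponding to $\gamma[0,T]$ under $g_T$ has length at most $\sqrt T/y$;
\item $g_T^{-1}$ maps intervals of length $y\sqrt T$ to sets of diameter less than $\rho$.
\end{itemize}
Between two arcs, the curve has a piece of diameter at least $\rho$. So the images of the sides of $\gamma_i$ and those of $\gamma_j$ are intervals at distance at least $y\sqrt T$ from each other. Conformal invariance yields $\operatorname{mod}\Gamma_{ij}\le C\log(1/y)$ for all $i<j$. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\section{The null-vector equation for $\SLE_{8/3}$}\label{sec:bpz}

We write $\partial_j$ and $\bar\partial_j$ for the Wirtinger derivatives in $z_j$. This section proves the following.

\begin{proposition}\label{prop:bpz}
For SLE in $\bH$ and $k\ge1$, the function $G=\bE[\tau(z_1)\cdots\tau(z_k)]$ satisfies, as a distribution on the set of distinct points,
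\begin{equation}\label{eq:bpz}
\Big[3\partial_1^2+\sum_{j\ne1}\frac{2\,\partial_j}{z_j-z_1}+\sum_j\frac{2\,\bar\partial_j}{\bar z_j-z_1}
+\frac2{z_1}\sum_j(\partial_j+\bar\partial_j)-\frac5{4z_1^2}\Big]G=0 .
\end{equation}
\end{proposition}

For $k=1$ this is a computation. With $G=(z+\bar z)/2|z|$ and $H=(z-\bar z)/2|z|$, we have $\partial G=H/2z$, $\bar\partial G=-H/2\bar z$ and $\partial^2G=(G-2H)/4z^2$. The left side of \eqref{eq:bpz} is then
\[
-\frac{G+H}{2z^2}-\frac H{z(\bar z-z)}=0 .
\]
For general $k$, we express the left side through a functional of the curve near $z_1$. Resampling then reduces the claim to the case $k=1$.

\subsection{A Ward identity}

Fix $\mu\in\bC$ with $|\mu|=1$. For real $f$ and complex $\beta$, put $\Lambda f=3\Real(\mu\,\partial^2f)$ and $\beta\cdot\nabla f=\beta\partial f+\bar\beta\bar\partial f$. Fix a smooth $\chi:\bR_+\to[0,1]$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Almost every $z$ has a unique closest point $p(z)$ on $\gamma$. Set
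\[
\chi_\ep(z)=\chi\Big(\frac{d(z)}\ep\Big),\qquad
T_\ep(z)=\frac{d(z)}\ep\,\chi'\Big(\frac{d(z)}\ep\Big)\Real\frac\mu{(p(z)-z)^2}.
\]
For a real test function $\varphi$, define
\begin{equation}\label{eq:X}
X_\ep(\varphi):=\int\tau\,(\varphi T_\ep+\chi_\ep\Lambda\varphi)\,dz
=\int\tau\,\big(\varphi T_\ep-3\Real(\mu\,\partial\chi_\ep\,\partial\varphi)\big)\,dz .
\end{equation}
The equality is an integration by parts, since $\tau\chi_\ep$ is Lipschitz. The last integrand vanishes where $d>2\ep$.

Given $D$ and $z\in D$, let $\zeta=\phi(z)$, $A=\mu\,\phi'(z)^2$ and $r=r_D(z)$. Define
\[
u(\xi)=\frac A{\xi-\zeta}+\frac{\bar A}{\xi-\bar\zeta}+\frac A\zeta+\frac{\bar A}{\bar\zeta},
\qquad v=\frac{u\circ\phi}{\phi'},\qquad t(z)=\frac54\Real\frac A{\zeta^2}.
\]
By Koebe's theorem, for $|w-z|\le r/2$,
\begin{equation}\label{eq:v}
v(w)=\frac\mu{w-z}+\beta(z)+O\Big(\frac{|w-z|}{r^2}\Big),\qquad
\beta=-\frac{3\mu\phi''}{2\phi'}+\frac1{\phi'}\Big(\frac{\bar A}{\zeta-\bar\zeta}+\frac A\zeta+\frac{\bar A}{\bar\zeta}\Big),
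\end{equation}
with $|\beta|\le C/r$ and $|\nabla\beta|+|t|\le C/r^2$.

Let $\psi(z_2,\dots,z_k)$ be a real test function whose variables stay away from $z$, and put
\[
Y=\int\psi\prod_{j\ge2}\tau(z_j),\qquad
\dot Y=\int\sum_{j\ge2}\operatorname{div}_{z_j}\big(\psi\,v(z_j)\big)\prod_{j\ge2}\tau(z_j).
\]
We also allow $Y=1$ and $\dot Y=0$.

\begin{lemma}\label{lem:ward}
For almost every $z$ with $r=r_D(z)>4\ep$, and $\ep$ small enough in terms of the support of $\psi$,
\[
\bE_D[\tau T_\ep Y]=(\beta\cdot\nabla-t)\,\bE_D[\tau\chi_\ep Y]-\bE_D[\tau\chi_\ep\dot Y]
+O\big(\|Y\|_\infty\,r^{-2}\,\bP_D[d(z)\le2\ep]\big).
\]
\end{lemma}

\begin{proof}
The function $u$ is real on $\bR$, vanishes at $0$ and is bounded at infinity. Fix a disc around $\zeta$ inside $\phi(B(z,\ep/2))$. For small $s$, the map $\Psi_s=\mathrm{id}+su$ is univalent in $\bH$ outside this disc. Apply \eqref{eq:restriction} to $\Psi_s$ and to $F=\tau(z)\chi_\ep(z)Y$, which vanishes on curves entering $B(z,\ep)$. Then differentiate at $s=0^+$; the difference quotients are bounded.

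Since $\frac58u'(0)=-t$, the right side gives $-t\,\bE_D[F]$. On the left, the curve moves along $v$. The sign $\tau(z)$ does not change, $Y$ has derivative $\dot Y$, and $d(z)$ has derivative $d\,\Real\big(v(p)/(p-z)\big)$. By \eqref{eq:v}, the derivative of $\chi_\ep(z)$ is therefore
\[
T_\ep-\beta\cdot\nabla\chi_\ep+O(r^{-2})\ind_{d\le2\ep}.
\]
Rearranging gives the claim.
\end{proof}

\begin{corollary}\label{cor:onearc}
If $\varphi$ is compactly supported in $\{z\in D:r_D(z)>4\ep\}$, then
\[
|\bE_D[X_\ep(\varphi)]|\le C\int\Big(\frac{|\varphi|}{r_D^2}+\frac{|\nabla\varphi|}{r_D}+|\nabla^2\varphi|\Big)\,\bP_D[d(z)\le2\ep]\,dz .
\]
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:ward} with $Y=1$ and integrate by parts. Up to the stated error, we may replace $\bE_D[\tau\chi_\ep]$ by $f=\bE_D[\tau]=G_1\circ\phi$, where $G_1=\cos\arg$. What remains is $\int\varphi\,(\Lambda+\beta\cdot\nabla-t)f$. This expression is real-linear in $\mu$. In the coefficient of $\mu$, the terms containing $\phi''$ cancel by \eqref{eq:v}. The rest is $\frac12\phi'^2$ times the left side of \eqref{eq:bpz} for $k=1$, evaluated at $\zeta$, and so it vanishes.
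\end{proof}

\subsection{From one point to many: proof of Proposition~\ref{prop:bpz}}

Take $D=\bH$ and discs as in Section~\ref{sec:arcs}. It suffices to test against $\varphi(z_1)\psi(z_2,\dots,z_k)$, with $\varphi$ supported in $B(z_0,\rho)$ and the variables of $\psi$ outside $\overline B$. By Lemma~\ref{lem:ward},
\[
\lim_{\ep\to0}\bE[X_\ep(\varphi)Y]=\Big\langle\Big(\Lambda_1+\beta\cdot\nabla_1-t+\sum_{j\ge2}v(z_j)\cdot\nabla_j\Big)G,\ \varphi\psi\Big\rangle .
\]
The coefficient of $\mu$ in this operator is half the operator in \eqref{eq:bpz}. As $\mu$ is arbitrary, we only have to show that the limit is zero.

Choose a $\cG_i$-measurable smooth function $\kappa_i$, equal to $1$ at the points of $D_i$ with $r_{D_i}\ge30\ep$, supported in those with $r_{D_i}\ge10\ep$, and with $|\nabla^j\kappa_i|\le C\ep^{-j}$ for $j\le2$. Let $X^i$ be the functional $X_\ep(\varphi\kappa_i)$ computed for the curve $\gamma_i$ in $D_i$.

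Consider the last integrand of \eqref{eq:X}. At a point $z$, the integrand of $X^i$ can be non-zero only if $r_{D_i}(z)\ge10\ep$ and $\dist(z,\gamma_i)\le2\ep$. This happens for at most one $i$, and then $r_{D_i}(z)\ge d_2(z)$. Where $d_2>30\ep$, the integrands of $X_\ep(\varphi)$ and $\sum_iX^i$ agree. Elsewhere both are $O(\ep^{-2})$. Hence
\[
\Big|X_\ep(\varphi)-\sum_iX^i\Big|\le C\int_{B(z_0,\rho)}d_2^{-2}\,\ind_{d_2\le30\ep}.
\]
Next, $Y$ is bounded and $\cG_i$-measurable. Lemma~\ref{lem:resample} and Corollary~\ref{cor:onearc} give
\[
\sum_i|\bE[X^iY]|\le C\sum_i\bE\int_{D_i\cap B(z_0,\rho)}\frac{\ind\{r_{D_i}\ge10\ep,\ \dist(z,\gamma_i)\le2\ep\}}{r_{D_i}^2}
\le C\,\bE\int_{B(z_0,\rho)}d_2^{-2}\,\ind_{d\le2\ep}.
\]
Both errors tend to $0$ in expectation, by Lemma~\ref{lem:fourarm} and dominated convergence. \qed

\subsection{The limit in the bulk}\label{sec:bulk}

Let $\nu_r$ be $c_2r^{-2/3}$ times the law of $(\gamma-i)/r$, and set
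\[
V^r_m(z_1,\dots,z_{2m})=\nu_r\Big[\prod_j\tau(z_j)=-1\Big].
\]
By (S2), we can choose $c_2$ so that $V^r_1(z,w)\to|z-w|^{2/3}$ locally uniformly. Moving $z_j$ to $z_j'$ changes $V^r_m$ by at most $V^r_1(z_j,z'_j)$. So every sequence $r\to0$ has a subsequence along which each $V_m^r$ converges locally uniformly to a function $V_m$ on $\bC^{2m}$. These limits satisfy
\begin{equation}\label{eq:Vbounds}
V_m(\mathbf z)\le C\max_{j,k}|z_j-z_k|^{2/3},\qquad
|V_m(\mathbf z)-V_{m-1}(\hat{\mathbf z})|\le|z_{i+1}-z_i|^{2/3},
\end{equation}
where $\hat{\mathbf z}$ is $\mathbf z$ with $z_i$ and $z_{i+1}$ removed.

Now substitute $G(i+r\mathbf z)=1-2c_2^{-1}r^{2/3}V^r_m(\mathbf z)$ in \eqref{eq:bpz} and multiply by $r^{4/3}$. The last three terms tend to $0$ as distributions. By symmetry in the points,
\begin{equation}\label{eq:Vbpz}
\cD_iV_m=0\qquad\text{for every }i ,
\end{equation}
where the derivatives in \eqref{eq:D} are now holomorphic ones.

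\section{Identifying the two sides: proof of Theorem~\ref{thm:identity}}\label{sec:identity}

\subsection{Solutions of the null-vector system}

Let $\cS$ be the space of functions that are holomorphic near the real chamber $\{z_1<\dots<z_{2m}\}$ and annihilated by $\cD_1,\dots,\cD_{2m}$.

For $J\subset\{1,\dots,2m\}$, write $\partial_J=\prod_{j\in J}\partial_j$. By induction on the order, the equations express every derivative of a solution as
\begin{equation}\label{eq:reduce}
\partial^\alpha F=\sum_Jc_{\alpha,J}\,\partial_JF ,
\end{equation}
where $c_{\alpha,J}$ is a homogeneous polynomial of degree $|\alpha|-|J|$ in the quantities $1/(z_j-z_k)$. The vector $(\partial_JF)_J$ thus solves a linear first-order system with analytic coefficients. Consequently, $\cS$ is finite-dimensional, its elements continue analytically along all paths of distinct points, and distributional solutions on the real chamber belong to $\cS$.

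The same argument applies to the derivatives $\partial_J\bar\partial_{J'}V_m$, using \eqref{eq:Vbpz} and its complex conjugate. It shows that $V_m$ is real-analytic, and that near the chamber
\[
V_m(\mathbf z)=\mathcal V_m(\mathbf z,\bar{\mathbf z})\qquad\text{for some }\mathcal V_m\in\cS\otimes\cS .
\]

\begin{lemma}\label{lem:frob}
\emph{(i)} Fix $i<2m$. Use the coordinates $u=z_{i+1}-z_i$, $z_i+z_{i+1}$ and the remaining $z_j$. Then $\cS=\mathcal A_i\oplus\mathcal B_i$, where near the wall $u=0$ the elements of $\mathcal A_i$ have the form $f$ and those of $\mathcal B_i$ the form $u^{1/3}f$, with $f$ holomorphic and even in $u$. In both cases, the leading coefficient $f|_{u=0}$ determines the solution.

\emph{(ii)} Every $F\in\bigcap_i\mathcal B_i$ is a polynomial times $\Pi:=\prod_{j<k}(z_k-z_j)^{1/3}$.
\end{lemma}

\begin{proof}
(i) By \eqref{eq:reduce}, the vector $\Phi=(|u|^{|J|}\partial_JF)_J$ satisfies $|\nabla\Phi|\le C|\Phi|/|u|$ near a generic point of the wall. So $F$ grows at most like a power of $1/|u|$ in sectors. The monodromy around $u=0$ acts on a finite-dimensional space. Hence $F$ is a finite sum of terms $u^a(\log u)^kf$ with $f$ holomorphic. The equation $(\cD_i+\cD_{i+1})F=0$ reads
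\[
6\,\partial_u^2F+\frac4u\,\partial_uF+\mathcal LF=0,
\]
where $\mathcal L$ has no derivative in $u$ and has coefficients that are holomorphic and even in $u$. The indicial roots are $0$ and $1/3$, and they do not differ by an integer. The Frobenius recursion gives the stated forms. The two parts are eigenvectors of the monodromy, so each is a solution.

(ii) By (i), $E=F/\Pi$ is holomorphic across each wall and symmetric in $z_i,z_{i+1}$ there. It is therefore unchanged by the half-twists that generate the braid group, and it extends to a single-valued symmetric function of distinct points. The generic points of a diagonal form a connected set. Along it, the polar Laurent coefficients of $E$ are holomorphic and vanish near the real wall, so they vanish everywhere. By Hartogs' theorem, $E$ is entire. Finally, $\bigcap_i\mathcal B_i$ is finite-dimensional and invariant under dilations, so $E$ has finitely many homogeneous components.
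\end{proof}

\subsection{The percolation side}

In the upper half-plane, consider the open arcs $I^+$ and $[x_{2k-1},x_{2k}]$ for $k\le m$. Let $P^R_\alpha(\mathbf x)$ be the limiting probability of the partition $\alpha$. We only consider partitions in which $I^+$ is not a singleton. The two half-planes are independent, so
\[
w_R(\mathbf x)=W^R(\mathbf x,\mathbf x),\qquad
W^R(\mathbf x,\mathbf x'):=\sum_{\alpha\sim\alpha'}P^R_\alpha(\mathbf x)P^R_{\alpha'}(\mathbf x').
\]
Here $\alpha\sim\alpha'$ means that $I^+$ is joined to $I^-$ once the $k$-th arcs of the two half-planes are identified for every $k$. For $\mathbf x\ne\mathbf x'$, the quantity $W^R$ is the same connection probability for two half-planes glued arc by arc.

By (P1), the functions $R^{1/3}P^R_\alpha$ are locally bounded and equicontinuous. Indeed, moving a point by $u$ matters only if there is an arm from an interval of length $u$ and, independently, an arm to $I^+$. By affine invariance, the derivatives in the marked points $\pm R$ in (P2) can be replaced by derivatives in $\mathbf x$ with coefficients $O(R^{-2})$. Hence subsequential limits of $R^{1/3}P^R_\alpha$ lie in $\cS$.

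Along a subsequence, $c_1R^{2/3}W^R$ therefore converges for every $m$ to some $\mathcal W_m\in\cS\otimes\cS$. By Cardy's formula, we can choose $c_1$ so that
\[
\mathcal W_1(\mathbf x,\mathbf x')=(x_2-x_1)^{1/3}(x'_2-x'_1)^{1/3}.
\]
By monotonicity, $\mathcal W_m(\mathbf x,\mathbf x')\le(x_{2m}-x_1)^{1/3}(x'_{2m}-x'_1)^{1/3}$.

Let $m\ge2$, $u=x_{i+1}-x_i$ and $u'=x'_{i+1}-x'_i$. We claim that as $u,u'\to0$,
\begin{equation}\label{eq:Wfusion}
\mathcal W_m(\mathbf x,\mathbf x')=\mathcal W_{m-1}(\hat{\mathbf x},\hat{\mathbf x}')+O\big((u^{1/3}+u'^{1/3})^2\big).
\end{equation}
Removing the two points amounts to changing the colour of the small arc between them. Suppose that this changes the event. If the arc is open, an open crossing passes through it. If it is closed, a closed path separating $I^+$ from $I^-$ passes through it. Its neighbours have the opposite colour, so in both cases two disjoint half-plane arms of one colour go from the arc to a macroscopic distance. In addition, each half-plane contains an arm from a fixed large disc to $I^\pm$. The BK inequality, independence and (P1) give \eqref{eq:Wfusion}.

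\subsection{Conclusion}

We prove by induction that $\mathcal V_m=\mathcal W_m$, for any choice of the two subsequences. This implies Theorem~\ref{thm:identity}. The case $m=1$ holds by our normalisations. Let $m\ge2$ and $\mathcal U=\mathcal V_m-\mathcal W_m$.

Fix $i$ and split each tensor into its four components along $\mathcal A_i\oplus\mathcal B_i$. For $\mathcal W_m$, the estimate \eqref{eq:Wfusion} shows that the two mixed components have zero leading coefficient, and that the $\mathcal A_i\otimes\mathcal A_i$ component has leading coefficient $\mathcal W_{m-1}$. For $\mathcal V_m$, use \eqref{eq:Vbounds} with $u$ in a small complex sector, where $u^{1/3}$ and $\bar u^{1/3}$ are linearly independent. It gives the same conclusion with $\mathcal V_{m-1}$.

By induction and Lemma~\ref{lem:frob}(i), $\mathcal U\in\mathcal B_i\otimes\mathcal B_i$ for every $i$. By Lemma~\ref{lem:frob}(ii),
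\[
\mathcal U(\mathbf z,\mathbf z')=\Pi(\mathbf z)\,\Pi(\mathbf z')\,P(\mathbf z,\mathbf z')
\]
for a polynomial $P$. The degree of $\Pi$ is $m(2m-1)/3\ge2$. So if $P\ne0$, the norm of the dilated tensor $\mathcal U(a\,\cdot,a\,\cdot)$ is at least $ca^4$ as $a\to\infty$.

On the other hand, the supremum over a small real box of pairs $(\mathbf x,\mathbf x')$ is a norm on $\cS\otimes\cS$. So is the supremum over the pairs $(\mathbf z,\bar{\mathbf z})$ with $\mathbf z$ in a small complex ball. The dilated $\mathcal W_m$ is $O(a^{2/3})$ in the first norm, and the dilated $\mathcal V_m$ is $O(a^{2/3})$ in the second, by \eqref{eq:Vbounds}. All norms on $\cS\otimes\cS$ are equivalent, so $P=0$. \qed

\section{The curve crosses a line many times}\label{sec:thick}

For $\ell>0$, the \emph{windows} are the intervals $[k\ell,(k+1)\ell]$, $k\in\mathbb Z$. A window is \emph{odd} if $\tau$ differs at its two endpoints. Let $\Sigma$ be a fixed finite union of segments with rational endpoints. We take $\ell$ in the sequence $1/k!$, so that $\Sigma$ is a union of windows when $\ell$ is small. Let $N$ be the number of odd windows in $\Sigma$.

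\begin{proposition}\label{prop:thick}
For every $\ep>0$, there exists $\theta>0$ such that for all $\ell$ small enough,
\[
\limsup_{r\to0}\nu_r[0<N<\theta\ell^{-1/3}]\le\ep .
\]
Moreover, $\limsup_{r\to0}\nu_r[N>0]\le C$.
\end{proposition}

By a union bound and scaling, we may assume that $\Sigma=[0,1]$. For a set $U$, let $Z(U)$ be $\ell^{1/3}$ times the number of odd windows of $\Sigma$ contained in $U$, and write $Z=Z(\Sigma)$. Summing (S3) over pairs of windows gives, for $x\in\Sigma\cap D$ and $\ell\le h\le r_D(x)/10$,
\begin{equation}\label{eq:second}
\bE_D\big[Z(B(x,h))^2\big]\le Ch^{4/3}r_D(x)^{-2/3}.
\end{equation}

We first show that hitting $\Sigma$ produces many odd windows with positive probability.

\begin{lemma}\label{lem:positive}
There exists $c_*>0$ with the following property. Let $D$ be contained in a disc of radius $1$, let $0<h''<h'$, and set $\Sigma'=\{x\in\Sigma\cap D:r_D(x)\ge h'\}$. For $\ell\le c_*h''$,
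\[
\bP_D[\gamma\cap\Sigma'\ne\emptyset]\le c_*^{-1}\,\bP_D\big[Z(D)\ge c_*h''^{1/3}\big]+Ch''/h'^2 .
\]
\end{lemma}

\begin{proof}
By (S3), choose $c_0>0$ so that $S_D(x)<c_0$ implies $\bP_D[d(x)\le r_D(x)/2]\le1/4$.

Suppose first that $S_D(x)\ge c_0$ for some $x\in\Sigma\cap D$ with $r:=r_D(x)\ge h''$. By (S2), each window in $B(x,r/10)$ is odd with probability at least $c(\ell/r)^{2/3}$. Thus $\bE_D[Z(B(x,r/10))]\ge cr^{1/3}$. By \eqref{eq:second} and the Paley--Zygmund inequality, $Z(D)\ge c_*h''^{1/3}$ with probability at least $c_*$.

In general, take an $h''/2$-net of $\Sigma'$ with at most $C/h''$ points. Stop the curve as soon as some net point $x$ has $S(x)\ge c_0$ and $r(x)\ge h''$ in the slit domain. If this time is finite, apply the previous paragraph in that domain. If it is infinite and $\gamma$ hits $\Sigma'$, then the distance from some net point to the boundary is halved repeatedly, from $h'$ down to $h''$, while $S<c_0$. For a given point, this has probability at most $C(h''/h')^2$.
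\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:thick}]
By (S3), the $\nu_r$-mass of curves hitting $\overline{B(0,100)}$ is bounded. This gives the second claim. By the Markov property at the hitting time, it suffices to bound $\bP_D[0<Z<\theta]$ uniformly over domains $D\supset B(0,100)$.

If $S_D(0)$ is small, then $\gamma$ is unlikely to hit $\Sigma$, by (S3). We may therefore assume that $S_D(0)$ is bounded below in terms of $\ep$. After normalising $|\phi(0)|=1$, the maps $\phi$ send $B(0,10)$ into a fixed compact subset of $\bH$ and are uniformly bi-Lipschitz there.

We claim that for all $\theta,\ep>0$ there exists $\theta'<\theta$ such that, for $\ell$ small,
\begin{equation}\label{eq:step}
\bP_D[0<Z<\theta']\le7c_*^{-1}\,\bP_D[\theta'\le Z<\theta]+\ep .
\end{equation}
Iterating gives $\theta_0>\theta_1>\dots>\theta_k$. The events $\{\theta_{j+1}\le Z<\theta_j\}$ are disjoint, so averaging \eqref{eq:step} yields $\bP_D[0<Z<\theta_k]\le7/(c_*k)+\ep$. The proposition follows.

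To prove \eqref{eq:step}, let $\ep'$ be small. For $0\le j\le1/h$, consider the discs $B_j=B(jh,3h)$ and $B'_j=B(jh,2h)$, with arcs $\gamma_{j,i}$, domains $D_{j,i}$ and $\sigma$-fields $\cG_{j,i}$ as in Section~\ref{sec:arcs}. We make two choices.
\begin{itemize}
\item[(1)] By \eqref{eq:second}, $\bP_D[\max_jZ(B(jh,4h))\ge\theta/2]\le Ch^{1/3}/\theta^2$. Fix $h<1/3$ so that this is at most $\ep'$.
\item[(2)] SLE is simple and transient. So there are $M_0$ and $h'<h$, independent of $D$, such that the following holds with probability at least $1-\ep'$. Each $B_j$ has at most $M_0$ arcs, and any two points of $\gamma\cap B(0,10)$ within distance $h'$ are joined by a piece of $\gamma$ of diameter less than $h$.
\end{itemize}
Let $E_{j,i}\in\cG_{j,i}$ be the event that $\gamma_{j,i}$ exists, that $\gamma$ does not hit $\Sigma$ before this arc, and that $Z(\bC\setminus\overline{B_j})<\theta/2$. Take $h''<h'$ so small that $\theta':=c_*h''^{1/3}\le\theta/2$.

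Suppose that $0<Z<\theta'$ and that the event in (2) holds. Let $x$ be the first point of $\Sigma$ hit by $\gamma$. Choose $j$ with $|x-jh|\le h$, and let $\gamma_{j,i}$ be the arc containing $x$. Then $E_{j,i}$ occurs and $r_{D_{j,i}}(x)\ge h'$. Lemmas~\ref{lem:resample} and~\ref{lem:positive} give
\[
\bP_D[0<Z<\theta']\le\ep'+\frac{CM_0h''}{h\,h'^2}+c_*^{-1}\sum_j\sum_{i\le M_0}\bP_D\big[E_{j,i},\ Z(D_{j,i})\ge\theta'\big].
\]
On each event of the last sum, $\gamma_{j,i}$ contains the first point of $\Sigma$ hit by $\gamma$. So at most seven of these events occur together. Each implies $Z\ge\theta'$, and also $Z<\theta$ unless the exceptional event in (1) occurs. Taking $\ep'$ and then $h''$ small proves \eqref{eq:step}.
\end{proof}

\section{Finite gluing: proof of Theorem~\ref{thm:main}}\label{sec:perco}

Fix $\lambda>0$ and let $\delta=\lambda\ell^{1/3}$, with $\ell$ so small that $\delta<1/2$. Attach to each window $I$ an independent uniform variable $U_I\in[0,1]$. We define two configurations $\eta^-\le\eta^+$, both equal to $\omega$ outside $L$. The sites of a window $I$ are open in $\eta^-$ if $U_I\le\delta$, and open in $\eta^+$ if $U_I\le1-\delta$; otherwise they are closed. Exchanging the colours in $\eta^+$ gives the law of $\eta^-$.

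A quad is \emph{generic} if its vertices have rational coordinates and lie off the real axis. Two generic quads $(Q,Q')$ form a \emph{cross} if some homeomorphism $\Theta$ of the plane maps $[-1,1]\times[-2,2]$ onto $Q$ and $[-2,2]\times[-1,1]$ onto $Q'$, sending the vertical sides to the ends. Thus $Q'$ is longer and thinner than $Q$.

\begin{proposition}[The two window models agree]\label{prop:A}
For every cross $(Q,Q')$ and $\ep>0$, there exists $\lambda$ such that
\[
\limsup_{\ell\to0}\limsup_{n\to\infty}\bP[\eta^+\in\cC(Q'),\ \eta^-\notin\cC(Q)]\le\ep .
\]
\end{proposition}

\begin{proposition}[From windows to sites]\label{prop:B}
Assume that $s_n/\sigma_n\to\infty$. For every generic quad $Q$ and all $\lambda,\ep>0$, there exists $K$ such that
\[
\limsup_{\ell\to0}\limsup_{n\to\infty}\bP[\eta^-\in\cC(Q)\text{ but }\cF_K(Q)\text{ fails}]\le\ep .
\]
\end{proposition}

We deduce the main results before proving these propositions.

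\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Q_0$ be a quad. By continuity of the conformal modulus, there is a cross $(Q,Q')$ such that every crossing of $Q$ contains a crossing of $Q_0$ for large $n$, and $\Cardy(Q')\ge\Cardy(Q_0)-\ep$. Choose $\lambda$ by Proposition~\ref{prop:A}, then $K$ by Proposition~\ref{prop:B} applied to $Q$ and to $(Q')^*$. For $\ell$ small and then $n$ large,
\begin{align*}
\bP[\cF_K(Q_0)]&\ge\bP[\eta^-\in\cC(Q)]-2\ep\ \ge\ \bP[\eta^+\in\cC(Q')]-4\ep\\
&=1-\bP[\eta^-\in\cC((Q')^*)]-4\ep\ \ge\ 1-\bP[\omega\in\cC((Q')^*)]-6\ep .
\end{align*}
The right side converges to $\Cardy(Q')-6\ep\ge\Cardy(Q_0)-7\ep$. Since $\cF_K(Q_0)$ implies $\omega\in\cC(Q_0)$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:defect}]
Apply Theorem~\ref{thm:main} to open crossings of $Q$ and to closed crossings of $Q^*$. With probability tending to $1$, whichever of the two exists in $\omega$ can be chosen to avoid the unmarked sites of $L$. It is then present in $\omega'$. For the last claim, take $s_n=2\min(p_n,1-p_n)$. Declare the unmarked sites of $L$ open if $p_n>1/2$ and closed otherwise.
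\end{proof}

\subsection{The two window models agree: proof of Proposition~\ref{prop:A}}

We extend the two crossings so as to reach the geometry of Theorem~\ref{thm:identity}. This uses Kesten's form of the Harris inequality \cite{Kes87}. Protruding quads are used in a similar way in \cite[Section 3.3]{DM22}.

Let $\Sigma=Q\cap Q'\cap\bR$. Choose $\rho$ large and four disjoint polygonal tubes in $B(0,2\rho)$ that leave the four protruding parts of the cross. The two \emph{open tubes} start in the components of $Q'\setminus Q$, avoid $Q$, and end vertically at $\pm2i\rho$. The two \emph{closed tubes} start in the components of $Q\setminus Q'$, avoid $Q'$, and end along the real axis near $\pm2\rho$. The cyclic orders match, so such tubes exist.

Define $\tilde\eta^-\le\tilde\eta^+$ by changing $\eta^\pm$ on $L\setminus\Sigma$. These sites are made open in $Q'\setminus Q$ and in the open tubes, and closed elsewhere. This can only help the event
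\[
E=\{\tilde\eta^+\text{ has an open crossing of }Q',\ \tilde\eta^-\text{ has a closed crossing of }Q^*\}.
\]

Let $O$ be the event that the two strips $\Theta(\pm[\frac32,2]\times[-1,1])$ are crossed by open paths in the second coordinate direction, and that these paths are joined to $I^+$ and $I^-$ respectively, through the open tubes and then the half-planes outside $B(0,2\rho)$. Let $O^*$ be the event that the strips $\Theta([-1,1]\times\pm[\frac32,2])$ are crossed by closed paths in the first coordinate direction, joined through the closed tubes to the real axis near $\pm2\rho$. By RSW and (P1), for large $n$,
\[
\bP[O]\ge cR^{-2/3}\qquad\text{and}\qquad\bP[O^*]\ge c .
\]

Condition on the windows and on the sites in $Q\cap Q'$. The crossing of $Q'$ and $O$ are then increasing events, the crossing of $Q^*$ and $O^*$ are decreasing events, and the two pairs depend on disjoint sets of sites. The Harris inequality gives $\bP[E\cap O\cap O^*]\ge cR^{-2/3}\bP[E]$.

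On this intersection, $I^+$ is joined to $I^-$ in $\tilde\eta^+$ but not in $\tilde\eta^-$. Let $\mathbf x^\pm$ be the points at which the colour of the line changes in $\tilde\eta^\pm$. Since $\tilde\eta^-\le\tilde\eta^+$,
\[
\limsup_{n\to\infty}\bP[E]\le CR^{2/3}\,\bE\big[w_R(\mathbf x^+)-w_R(\mathbf x^-)\big].
\]

Let $R\to\infty$ and apply Theorem~\ref{thm:identity} to the finitely many possible values of $\mathbf x^\pm$. The product of $\tau$ over $\mathbf x^\pm$ equals $\varsigma\,(-1)^{N^\pm}$. Here $N^\pm$ is the number of odd windows of $\Sigma$ that are open in $\eta^\pm$, and the sign $\varsigma$ comes from the deterministic open intervals. Averaging over the variables $U_I$ gives $\varsigma(1-2\delta)^N$ for $\mathbf x^-$ and $\varsigma(2\delta-1)^N$ for $\mathbf x^+$. The two agree when $N=0$. Hence
\[
\limsup_{n\to\infty}\bP[E]\le C\limsup_{r\to0}\nu_r\big[(1-2\delta)^N\ind_{N>0}\big]\le C(\ep'+e^{-2\lambda\theta}),
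\]
where $\theta$ is given by Proposition~\ref{prop:thick} for $\ep'$. The constant $C$ depends only on the cross. Choose $\ep'$ small and then $\lambda$ large. \qed

\subsection{From windows to sites: proof of Proposition~\ref{prop:B}}

Call a circuit \emph{good} if it is open in $\omega$ and contains exactly two sites of $L$, both marked.

\begin{lemma}\label{lem:circuit}
Assume that $s_n/\sigma_n\to\infty$. There exists $c>0$ such that for fixed $x\in\bR$ and $r>0$, and for $n$ large, the annulus $B(x,2r)\setminus B(x,r)$ contains a good circuit around $x$ with probability at least $c$.
\end{lemma}

\begin{proof}
Let $X$ count the marked open sites of $L$ within distance $r/100$ of $x+3r/2$ that are joined to distance $r/5$ by an open path in each of the two half-planes. By (P1), $\bE[X]\asymp s_n\,nr\,\pi^+(nr)^2$, which tends to infinity. Two sites at distance $k/n$ are both counted with probability at most $Cs_n^2\pi^+(k)^2\pi^+(nr)^2$. By \eqref{eq:sumpi}, $\bE[X^2]\le\bE[X]+C\,\bE[X]^2$, so $\bP[X>0]\ge c$. The same holds near $x-3r/2$.

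In each half-plane, RSW provides open half-circuits at distance between $r/20$ and $r/10$ from the points $x\pm3r/2$, and an open path joining them inside the annulus. All these events are increasing, and together they produce a good circuit.
\end{proof}

A \emph{chain} of length $k$ is a sequence of distinct windows $I_1,\dots,I_k$, open in $\eta^-$, for which there are disjoint open paths $\xi_0,\dots,\xi_k$ in $Q\setminus L$ as follows. The path $\xi_0$ joins the first end of $Q$ to $I_1$, the path $\xi_i$ joins $I_i$ to $I_{i+1}$, and $\xi_k$ joins $I_k$ to the second end. Paths between adjacent sets may be empty.

Every crossing in $\eta^-$ that meets $L$ yields a chain: follow it, and on entering a window jump to the last visit to that window. A crossing that avoids $L$ already implies $\cF_0(Q)$.

Let $x_i$ be the centre of $I_i$, and let $b(x)=\max(\ell,\dist(x,\partial Q))$. By BK and (P1), in the limit $n\to\infty$ a given sequence is a chain with probability at most
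\begin{align}
&(C\delta)^k\Big(\frac\ell{b(x_1)}\Big)^{1/3}\Big(\frac\ell{b(x_k)}\Big)^{1/3}\prod_{i<k}\Big(\frac\ell{|x_{i+1}-x_i|}\Big)^{2/3}\nonumber\\
&\qquad\le(C\lambda\ell)^k\big(b(x_1)^{-2/3}+b(x_k)^{-2/3}\big)\prod_{i<k}|x_{i+1}-x_i|^{-2/3}.\label{eq:chain}
\end{align}
Since $Q$ is generic, $b^{-2/3}$ has a bounded integral over $Q\cap\bR$. When we sum \eqref{eq:chain} starting from one end of the chain, each step contributes at most $C\lambda$. A step restricted to length less than $h$ contributes at most $C\lambda h^{1/3}$. We discard three unlikely situations.

\smallskip\noindent\emph{Long chains.} Fix $h_0$ with $C\lambda h_0^{1/3}\le1/2$. By RSW and BK, there is $M_0$ such that, with probability at least $1-\ep/4$, the quad contains at most $M_0$ disjoint open paths of diameter at least $h_0/2$. On this event, a chain has at most $M_0$ steps of length $h_0$ or more. The expected number of such chains of length $k$ is at most $C'k^{M_0}2^{-k}$, where $C'$ depends on $\lambda$ and $M_0$. So there is $k_0$ such that, with probability at least $1-\ep/2$, every chain has length at most $k_0$.

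\smallskip\noindent\emph{Short steps.} Consider chains of length at most $k_0$ that have a step shorter than $h$ or a window within distance $h$ of $\partial Q$. Convolving $b^{-2/3}$ with $|x|^{-2/3}$ over $Q\cap\bR$ gives at most $Cb^{-2/3}$. So by \eqref{eq:chain}, their expected number is at most $C'h^{1/3}$, where $C'$ depends on $\lambda$ and $k_0$. Fix $h$ so that this is at most $\ep/4$.

\smallskip\noindent\emph{Bad windows.} Call a window with centre $x$ \emph{bad} if $B(x,h/3)\setminus B(x,\ell)$ contains no good circuit around $x$. By Lemma~\ref{lem:circuit} applied in dyadic annuli, this has probability at most $C(\ell/h)^c$ for large $n$. Given the variables $U_I$, being bad is a decreasing event and being a chain is an increasing one. By the Harris inequality, the expected number of chains of length at most $k_0$ containing a bad window is at most $C'(\ell/h)^c$. This tends to $0$ with $\ell$.

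\smallskip
Outside these situations, take any chain. Each $I_i$ is surrounded by a good circuit contained in $Q$, and both $\xi_{i-1}$ and $\xi_i$ meet this circuit. The union of the paths and the circuits contains a crossing of $Q$ in $\omega$. It uses at most $2k_0$ sites of $L$, all marked. This proves the proposition with $K=2k_0$. \qed

\subsection{Sharpness: proof of Proposition~\ref{prop:sharp}}

A simple open path crossing $[-1,1]^2$ from top to bottom visits distinct sites $x_1,\dots,x_k$ of $L$, for some $k\ge1$. They are joined to each other and to the two sides by disjoint half-plane paths. By BK, a given sequence of sites plays this role with probability at most
\[
(Cp_n)^k\,\pi^+(n)^2\prod_{i<k}\pi^+(n|x_{i+1}-x_i|)^2 .
\]
Summing with \eqref{eq:sumpi} bounds the crossing probability by $\sum_{k\ge1}(Cp_n/\sigma_n)^k$, which tends to $0$. \qed

\end{document}
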